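# Sharp thresholds for one-dimensional stable SDEs with distributional drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a symmetric $\alpha$-stable process on $\mathbb R$, $1<\alpha<2$. Athreya, Butkovsky and Mytnik proved that $dX=b(X)dt+dL$ has a unique strong solution if $b\in\mathcal C^\beta$ with $\beta>(1-\alpha)/2$. We prove strong well-posedness at the endpoint $\beta=(1-\alpha)/2$, beyond it by an optimal logarithmic factor, and on a larger Besov–Morrey class. Below the endpoint, strong existence and pathwise uniqueness can both fail. Weak well-posedness and stability hold for every $b\in\mathcal C^\beta$ with $\beta>2(1-\alpha)/3$, without any enhancement of the drift, and stability fails at this second exponent.

## 1. Introduction

Throughout, $\alpha\in(1,2)$ and
$$a=\alpha-1.$$
The Lévy process $L$ satisfies $\mathsf Ee^{i\xi L_t}=e^{-t|\xi|^\alpha}$. Its Lévy measure is $\nu(dz)=c_\alpha|z|^{-1-\alpha}dz$, its compensated jump measure is $\tilde N$, and its generator is $\mathcal Lf(y)=\int[f(y+z)-f(y)-zf'(y)]\nu(dz)$. We study
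$$X_t=x+\int_0^tb(X_r)\,dr+L_t\tag{1.1}$$
for a distribution $b$ and an arbitrary $x\in\mathbb R$. We write $\mathcal C^\beta=B^\beta_{\infty,\infty}$.

### Known results

* Athreya, Butkovsky and Mytnik [ABM] proved strong existence and pathwise uniqueness for $b\in\mathcal C^\beta$, $\beta>-a/2$. To my knowledge this is still the best strong result on the scale $\mathcal C^\beta$.
* Ling and Zhao [LZ] and Chaudru de Raynal and Menozzi [CM] proved weak well-posedness in any dimension. The paper [CM] allows time-dependent Besov drifts and gives pathwise uniqueness in dimension one. Both require regularity strictly above $-a/2$.
* Mytnik and Weinberger [MW] proved strong well-posedness for finite measures in the Kato classes $K_\eta$, $\eta<a$.
* Kremp and Perkowski [KP1, KP2] proved weak well-posedness for $\beta>-2a/3$ for *enhanced* drifts, where a resonant product is supplied as additional data.
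* Pathwise non-uniqueness is known for one-dimensional Brownian equations [Ba, BC], for multiplicative stable noise [BBC], and for planar time-dependent drifts with additive Brownian or fractional noise [HR]. I know of no earlier example for (1.1). When $b$ is a function, weak uniqueness for (1.1) implies pathwise uniqueness [Pi].

### Drifts and solutions

Fix a smooth even $\chi$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. Let $S_j$ be the Fourier multiplier $\chi(2^{-j}\xi)$ for $j\ge0$, and $S_j=0$ for $j<0$. Put $\Delta_j=S_j-S_{j-1}$. We write $b_j=\Delta_jb$, and likewise for $f,g,h,u,v,w$. Define
$$\|f\|_p=\sup_{|I|\le1}\Big(|I|^{a-1}\int_I|f|^p\Big)^{1/p},\qquad \|f\|_{\gamma,p}=\sup_{j\ge0}2^{j\gamma}\|f_j\|_p .$$
Here $I$ runs over intervals, and $\|\cdot\|_\infty$ is the supremum norm. The second norm defines a Besov–Morrey space $\mathcal N^\gamma_p$ (cf. [KY]). These spaces grow as $p$ decreases, and $\mathcal N^\gamma_\infty=\mathcal C^\gamma$. Set
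$$\mathcal W=\bigcup_{s<2a/3}\mathcal N_3^{-s}\ \supset\bigcup_{\beta>-2a/3}\mathcal C^\beta .$$

An *approximating sequence* for $b\in\mathcal W$ is a sequence $b^n\in C_b^\infty$ converging to $b$ in $\mathcal N_3^{-s}$ for some $s<2a/3$. An example is $S_nb$. We denote by $X^n$ the classical solution with drift $b^n$.

Call $(f,F)$ a *test pair* for $b$ if there are an approximating sequence $b^n$, a constant $c$, and functions $f^n(y)=cy+u^n(y)$ with $u^n\in C_b^\infty$, such that
$$\|f^n-f\|_{C_b^1}\to0,\qquad\|\mathcal Lf^n+b^n(f^n)'-F\|_\infty\to0 .$$
The next definition is in the spirit of [FRW].

**Definition.** Let $L$ be a Lévy process with respect to a filtration. An adapted càdlàg process $X$ with $X_0=x$ is a *solution* of (1.1) if, for every test pair,
$$f(X_t)=f(x)+\int_0^tF(X_r)dr+M^f_t,\qquad M_t^f=\int_0^t\!\!\int[f(X_{r-}+z)-f(X_{r-})]\tilde N(dr,dz).$$
It is *strong* if it is adapted to the completed filtration of $L$.

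Proposition 5 shows that this gives the solution of [ABM] when $\beta>-a/2$. It also gives an equivalent definition in the style of [ABM] at the endpoint.

### New results

**Theorem 1 (strong solutions).** Assume one of the following.

(a) $b\in\mathcal N_q^{-a/2}$ for some $q\in(2,\infty]$. This includes every $b\in\mathcal C^{(1-\alpha)/2}$.

(b) $\|b_j\|_\infty\le m_j2^{ja/2}$, where $m_j\ge1$, $m_{j+1}/m_j\to1$ and $\sum_jm_j^{-2}=\infty$.

Then $b\in\mathcal W$, equation (1.1) has a strong solution $X$, and pathwise uniqueness holds. For every approximating sequence, $X^n\to X$ in probability, locally uniformly in time.

**Theorem 2 (no strong solution).** Let $b\in\mathcal C^\beta$ with $\beta>-2a/3$, and let $O$ be an open set containing $x$. Put
$$\mu_k=2^{-ka/2}\inf_{y\in O}\ \sup_{\bar y\in\mathbb R}\frac{|b_k(\bar y)|}{(1+2^k|y-\bar y|)^2}.$$
If $\sum_{k\ge k_0}\mu_k^{-2}<\infty$ for some $k_0$, then (1.1) has no strong solution. Moreover, there are two solutions with the same noise and filtration that almost surely differ on every interval $[0,\tau]$, $\tau>0$.

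**Theorem 3 (weak solutions).**

(a) For every $b\in\mathcal W$ a solution exists, and the law of $(X,L)$ is unique. For every approximating sequence, $(X^n,L)\to(X,L)$ in law.

(b) There are $b^n\in C_b^\infty$ with $\|b^n\|_{\mathcal C^{-2a/3}}\to0$ whose solutions converge in probability to $x+L_t+c_*t$, where $c_*=(1-2^{2-\alpha})/4\ne0$.

**Corollary 4.**

(i) Let $p,q\in[1,\infty]$ and assume the subcriticality condition $\beta-1/p>1-\alpha$. Then (1.1) is strongly well-posed for all $b\in B^\beta_{p,q}$ **if and only if** $\beta\ge(1-\alpha)/2$.

(ii) Let $b(y)=\sum_{k\ge1}m_k2^{ka/2}\cos(2^ky)$ with $m_k\ge1$ and $m_{k+1}/m_k\to1$. A strong solution exists **if and only if** $\sum m_k^{-2}=\infty$. For $m_k=k^\gamma$, $\gamma\ge0$, this means $\gamma\le1/2$.

(iii) Theorem 1(a) applies to every signed Radon measure with $|b|(I)\le C|I|^{1-\eta}$ for $|I|\le1$, where $0\le\eta<a$. So it covers all the drifts in the strong theorem of [MW].

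(iv) Let $\alpha\in(7/4,2)$ and let $b$ be periodic white noise, as for the stable Brox diffusion of [KP1]. For almost every $b$ there is no strong solution.

In contrast to (iv), the Brownian Brox equation has a strong solution [HLM].

For the last statement, a *mollifier* is an **even** Schwartz function $\rho$ with $\int\rho=1$. For $0<\varepsilon\le1$ put $\rho_\varepsilon=\varepsilon^{-1}\rho(\cdot/\varepsilon)$ and $b^\varepsilon=\rho_\varepsilon*b$. Write
$$A=X-x-L,\qquad A^\varepsilon_t=\int_0^tb^\varepsilon(X_r)dr,\qquad [B]_\kappa=\sup_{0\le r<t\le T}\frac{\|B_t-B_r\|_{L^2(\Omega)}}{(t-r)^\kappa}.$$
Bounds on $[\,\cdot\,]_\kappa$ are meant for every $T$, with constants depending on $T$.

**Proposition 5 (the notion of solution).**

(i) Let $b\in\mathcal W$ and let $X$ be a solution. Then $A$ is continuous, and for every mollifier
$$[A-A^\varepsilon]_{\kappa_0}\le C\varepsilon^\eta\quad\text{for some }\eta>0,\ \kappa_0>\tfrac12.\tag{1.2}$$
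In particular $A^\varepsilon\to A$ in probability, locally uniformly in time.

(ii) Let $b\in\bigcap_{\beta<-a/2}\mathcal C^\beta$. An adapted process $X=x+A+L$, with $A$ continuous and $A_0=0$, is a solution if and only if (1.2) holds for some mollifier and
$$[A]_\kappa<\infty\quad\text{for all }\kappa<1-\tfrac a{2\alpha}.\tag{1.3}$$

(iii) If $b\in\mathcal C^\beta$ with $\beta>-a/2$, the solution is that of [ABM].

Condition (1.3) is the moment condition of [ABM] at $\beta=-a/2$. Condition (1.2) replaces their requirement that the drift integrals converge along all smooth approximations of $b$. The remark at the end of Section 8 shows that some such change is necessary at the endpoint. Part (ii) covers $\mathcal C^{-a/2}$, Theorem 1(b), and the counterexamples in Corollary 4(i) and (ii).

### Methods

We use the Zvonkin transform as in [ABM] and the paracontrolled ansatz of [GIP, KP1]. The main analytic point is that $\partial(\lambda-\mathcal L)^{-1}$ is an odd operator. The resonant term that would normally require an enhancement is therefore a total derivative. A similar symmetrisation is used for the SQG equation [Re]. The uniqueness proof combines the Yamada–Watanabe functions [YW] with an occupation estimate, following an idea of Le Gall [LG]. The idea of producing two solutions by slightly decorrelating their noises goes back to Barlow [Ba].

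## 2. Preliminaries

The norms $\|\cdot\|_p$ are translation invariant and nondecreasing in $p$. They satisfy Hölder's inequality and $\|\psi*f\|_p\le\|\psi\|_{L^1}\|f\|_p$. If $f$ has spectrum in $\{|\xi|\le C2^j\}$, $j\ge0$, then
$$\|f'\|_p\lesssim2^j\|f\|_p,\qquad\|f\|_q\lesssim2^{j(a/p-a/q)}\|f\|_p\quad(p\le q).\tag{2.1}$$
Indeed, $f=\psi*f$ for a Schwartz kernel at scale $2^{-j}$, which gives the first bound. The average of $|f|$ over any interval of length $2^{-j}$ is at most $2^{ja/p}\|f\|_p$, which gives the second bound for $q=\infty$. For other $q$ use $\|f\|_q^q\le\|f\|_\infty^{q-p}\|f\|_p^p$. Hence
$$\mathcal N_q^\gamma\subset\mathcal N_p^\gamma\subset\mathcal N_q^{\gamma-a/p+a/q}\qquad(p\le q).\tag{2.2}$$
By (2.2) with $q=\infty$ and Fatou's lemma, these spaces are complete.

We use the usual *summation rule*, proved by applying $\Delta_j$ term by term. Suppose $\|f^{(k)}\|_p\le2^{-k\gamma}$. Then $\|\sum_kf^{(k)}\|_{\gamma,p}\lesssim1$ if the spectra lie in annuli $|\xi|\asymp2^k$, or if they lie in balls $|\xi|\lesssim2^k$ and $\gamma>0$.

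Let $\mathcal P_k=\{(i,j):i,j\ge0,\ |i-j|\le2,\ \max(i,j)=k\}$ and
$$g\prec f=\sum_jS_{j-3}g\;f_j,\qquad g\circ f=\sum_{k\ge0}\ \sum_{(i,j)\in\mathcal P_k}g_if_j .$$
Thus $gf=g\prec f+f\prec g+g\circ f$. For $1/\ell=1/p+1/q\le1$, the summation rule gives
$$\begin{aligned}\|g\prec f\|_{\gamma,p}&\lesssim\|g\|_\infty\|f\|_{\gamma,p},\\ \|g\prec f\|_{\gamma+\gamma',\ell}&\lesssim\|g\|_{\gamma',q}\|f\|_{\gamma,p}&&(\gamma'<0),\\ \|g\circ f\|_{\gamma+\gamma',\ell}&\lesssim\|g\|_{\gamma',q}\|f\|_{\gamma,p}&&(\gamma+\gamma'>0).\end{aligned}\tag{2.3}$$

For $\lambda\ge1$ put
$$R_\lambda=(\lambda-\mathcal L)^{-1},\qquad K_\lambda=\partial R_\lambda,\qquad K_\lambda^\varepsilon f=K_\lambda(f-\rho_\varepsilon*f).$$
Measure a convolution kernel $\psi$ at level $j$ by $\int(1+2^j|z|)|\psi(z)|dz$. Up to constants, the kernels of $\Delta_jR_\lambda$, $\Delta_jK_\lambda$ and $\Delta_jK^\varepsilon_\lambda$ then have size at most
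$$\frac1{\lambda+2^{j\alpha}},\qquad\frac{2^j}{\lambda+2^{j\alpha}},\qquad\frac{2^j\min(1,\varepsilon2^j)}{\lambda+2^{j\alpha}}.\tag{2.4}$$
For $j\ge1$ this follows by rescaling the symbols, which are smooth on the annulus. For $j=0$ use $R_\lambda f=\int_0^\infty e^{-\lambda t}\mathsf Ef(\cdot+L_t)dt$ and $\mathsf E|L_t|=Ct^{1/\alpha}$. Summing over $j$ gives
$$\|R_\lambda v\|_\infty+\lambda^{-1/\alpha}\|(R_\lambda v)'\|_\infty\lesssim\lambda^{\gamma/\alpha-1}\|v\|_{\mathcal C^{-\gamma}}\qquad(0<\gamma<a).\tag{2.5}$$

## 3. The resolvent equation

Fix parameters
$$3\le p\le\infty,\qquad a/2<s<2a/3,\qquad a/3<\theta<a-s.\tag{3.1}$$
Then $a/p<\theta<s<2\theta$ and $s-\theta<a/3$. Put $\delta=a-s-\theta>0$ and $\sigma=s+a/p$, so that $\sigma+\delta<a$. By (2.2),
$$\mathcal N_p^\theta\subset L^\infty,\qquad\mathcal N_{p/3}^{2\theta-s}\subset\mathcal N_{p/2}^{\theta-s}\subset\mathcal N_p^{-s}\subset\mathcal C^{-\sigma}.\tag{3.2}$$

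Let $b\in\mathcal N_p^{-s}$ and write $\|b\|=\|b\|_{-s,p}$. Define
$$\mathbb D=\mathcal N_p^\theta\times\mathcal N_{p/2}^{\theta-s},\qquad V_b(g,h)=g\prec b+h,\qquad J_bw=(w,\ b\prec w+b\circ w).$$
The map $V_b:\mathbb D\to\mathcal N_p^{-s}$ is bounded. If $b$ or $w$ is smooth, then $V_bJ_bw=bw$. The pair $\zeta_b=(1,S_2b)$ satisfies $V_b\zeta_b=b$.

For a convolution operator $K$, let $\psi_j$ be the kernel of $\Delta_jK$ and put
$$|K|=\sup_j2^{j(s+\theta)}\int(1+2^j|z|)|\psi_j(z)|dz.$$
Call $K$ *odd* if every $\psi_j$ is odd. The operators $K_\lambda$ and $K^\varepsilon_\lambda$ are odd, and (2.4) gives
$$|K_\lambda|\lesssim\lambda^{-\delta/\alpha},\qquad|K_\lambda^\varepsilon|\lesssim\varepsilon^\delta.\tag{3.3}$$

**Lemma 6 (cancellation).** If $K$ is odd and $|K|<\infty$, then $J_bKV_b$ is a well-defined operator on $\mathbb D$, and
$$\|J_bKV_b\|\lesssim|K|(1+\|b\|)^2,\qquad\|J_bKV_b-J_{\tilde b}KV_{\tilde b}\|\lesssim|K|(1+\|b\|+\|\tilde b\|)\|b-\tilde b\|.$$

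*Proof.* Assume $|K|=1$ and $\|(g,h)\|_{\mathbb D}=1$, and put $w=KV_b(g,h)$. The operator $K$ gains $s+\theta$ derivatives, so $w\in\mathcal N_p^\theta$ and $Kh\in\mathcal N_{p/2}^{2\theta}$. By (2.3) and (3.2), the terms $w$, $b\prec w$ and $b\circ Kh$ obey both asserted bounds. It remains to show that the series $\Pi(b)=b\circ K(g\prec b)$ converges in $\mathcal S'$ and that
$$\|\Pi(b)\|_{\theta-s,p/2}\lesssim\|b\|^2.\tag{3.4}$$
Since $\Pi$ is quadratic, its Lipschitz bound then follows by polarisation.

*Step 1: a commutator.* For $j\le k\le j+2$ put $\mathcal E_{j,k}=\Delta_jK(g\prec b)-S_kg\,Kb_j$. Then
$$\mathcal E_{j,k}(y)=\sum_{|l-j|\le3}\int\psi_j(z)\,[S_{l-3}g(y-z)-S_kg(y)]\,b_l(y-z)\,dz.$$
We have $\|S_{l-3}g-S_kg\|_p\lesssim2^{-j\theta}$ and $\|(S_kg)'\|_p\lesssim2^{k(1-\theta)}$. So the bracket has $\|\cdot\|_p$-norm $\lesssim2^{-j\theta}(1+2^j|z|)$, and
$$\|\mathcal E_{j,k}\|_{p/2}\lesssim2^{j(s-\theta)}\|b\|\int(1+2^j|z|)|\psi_j(z)|dz.\tag{3.5}$$
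This bound does not use oddness. For $(i,j)\in\mathcal P_k$ it gives $\|b_i\mathcal E_{j,k}\|_{p/3}\lesssim2^{-k(2\theta-s)}\|b\|^2$. By the summation rule, $\sum_k\sum_{\mathcal P_k}b_i\mathcal E_{j,k}$ has norm $\lesssim\|b\|^2$ in $\mathcal N_{p/3}^{2\theta-s}$.

*Step 2: the remaining sum $\sum_kS_kg\sum_{\mathcal P_k}b_iKb_j$.* On the blocks occurring in $\mathcal P_k$, the operator $K$ is convolution with the odd kernel $\bar\psi_k=\sum_{k-3\le l\le k+1}\psi_l$. Define
$$\Phi_k(y)=-\frac12\sum_{(i,j)\in\mathcal P_k}\int\bar\psi_k(z)\int_0^zb_i(y+t)\,b_j(y+t-z)\,dt\,dz.$$
Since $\bar\psi_k$ is odd and $\mathcal P_k$ is symmetric,
$$\Phi_k'(y)=\frac12\sum_{\mathcal P_k}\int\bar\psi_k(z)\,[b_i(y)b_j(y-z)-b_i(y+z)b_j(y)]\,dz=\sum_{\mathcal P_k}b_i(y)\,Kb_j(y).$$
Moreover,
$$\|\Phi_k\|_{p/2}\lesssim2^{2ks}\|b\|^2\int|z||\bar\psi_k(z)|dz\lesssim2^{-k(1+\theta-s)}\|b\|^2.$$
The remaining sum equals
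$$\Big(\sum_kS_kg\;\Phi_k\Big)'-\sum_k(S_kg)'\,\Phi_k .$$
All terms have spectra in balls $|\xi|\lesssim2^k$. Since $1+\theta-s>0$, the first series is bounded in $\mathcal N_{p/2}^{1+\theta-s}$. The terms of the second series have $\|\cdot\|_{p/3}$-norm $\lesssim2^{-k(2\theta-s)}\|b\|^2$, so it is bounded in $\mathcal N_{p/3}^{2\theta-s}$. Now (3.2) gives (3.4). ∎

Put $\mathcal A_b=J_bK_\lambda V_b$. By (3.3) there is $\lambda_0$ such that $\|\mathcal A_{\tilde b}\|\le1/2$ whenever $\lambda\ge\lambda_0$ and $\|\tilde b\|\le\|b\|+1$. For such $\lambda$ define
$$U_b=R_\lambda V_b(1-\mathcal A_b)^{-1}:\mathbb D\to C_b^1 .$$
By Lemma 6 and (2.5), $U_b\zeta$ is jointly continuous in $(b,\zeta)$. If $u=U_b\zeta$, then
$$u=R_\lambda v,\qquad v=V_b(\zeta+J_bu'),\qquad\|v\|_{\mathcal C^{-\sigma}}\lesssim(1+\|b\|)\|\zeta\|_{\mathbb D},\tag{3.6}$$
uniformly in $\lambda\ge\lambda_0$.

Suppose $b$ and $V_b\zeta$ lie in $C_b^\infty$. Then $u=R_\lambda(V_b\zeta+bu')$, and iterating the gain of $a$ derivatives gives $u\in C_b^\infty$. So $u$ solves $\lambda u-\mathcal Lu-bu'=V_b\zeta$. It is the only solution in $C_b^\infty$, since Itô's formula identifies any such solution with the resolvent of the classical SDE applied to $V_b\zeta$.

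Call parameters (3.1) *admissible for $b$* if $b\in\mathcal N_p^{-s'}$ for some $s'<s$. Then $S_nb\to b$ in $\mathcal N_p^{-s}$. Every $b\in\mathcal W$ has admissible parameters with $p=3$ and $s$ arbitrarily close to $2a/3$.

**Lemma 7.** Every test pair can be realised along every approximating sequence. For any admissible parameters and any $\lambda\ge\lambda_0$, the test pairs are exactly
$$(c\,\mathrm{id}+u,\ \lambda u-h),\qquad u=U_b\big(c\zeta_b+(0,h)\big),\tag{3.7}$$
with $c\in\mathbb R$ and $h$ bounded and uniformly continuous.

*Proof.* Let smooth $b^n$ converge to $b$ in $\mathcal N_p^{-s}$. Suppose $(c\,\mathrm{id}+u,F)$ is realised along $b^n$. Then
$$h^n:=\lambda u^n-\mathcal Lu^n-b^n(c+(u^n)')$$
converges uniformly to $h=\lambda u-F$. Also $u^n=U_{b^n}(c\zeta_{b^n}+(0,h^n))$ for large $n$. Since $L^\infty\subset\mathcal N_{p/2}^{\theta-s}$, continuity gives (3.7). Conversely, given $c$ and $h$, take smooth $h^n\to h$ uniformly and define $u^n$ by the same formula. This realises (3.7) along $b^n$.

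Any two approximating sequences converge in a common space $\mathcal N_3^{-s}$, which proves the first claim. The second follows by using the sequence $S_nb$. ∎

## 4. Proof of Theorem 3(a)

For an adapted càdlàg process $X$ and $w\in C_b^1$, put
$$\mathcal I_t(w)=w(x)-w(X_t)+\lambda\int_0^tw(X_r)dr+M_t^w .$$
Fix admissible parameters and $\lambda\ge\lambda_0$. By Lemma 7, $X$ is a solution if and only if
$$\mathcal I_t\big(U_b(c\zeta_b+(0,h))\big)=cA_t+\int_0^th(X_r)dr\quad\text{for all }c,h.\tag{4.1}$$
We have $\int\min(1,\lambda^{1/\alpha}|z|)^2\nu(dz)=C\lambda$. So (2.5) and the Itô isometry give
$$\|\mathcal I_t(R_\lambda v)-\mathcal I_r(R_\lambda v)\|_{L^2}\lesssim(1+\lambda(t-r))\,\lambda^{\gamma/\alpha-1}\|v\|_{\mathcal C^{-\gamma}}\qquad(0<\gamma<a).\tag{4.2}$$
Take $c=1$, $h=0$ and $\lambda=\max(\lambda_0,(t-r)^{-1})$. By (3.6), every solution satisfies
$$[A]_{1-\sigma/\alpha}\le C,\qquad\text{where }1-\sigma/\alpha>1/\alpha>1/2.\tag{4.3}$$
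The constant is uniform for $\|b\|$ in bounded sets. In particular, $A$ is continuous by Kolmogorov's criterion.

**Lemma 8.** For $i=1,2$ let $(b^{n,i})_n$ be approximating sequences for $b$. Let $(L^{n,1},L^{n,2})$ be two-dimensional Lévy processes whose components have the law of $L$. Assume that $L^{n,1}-L^{n,2}\to0$ in probability, locally uniformly. Let $X^{n,i}=x+A^{n,i}+L^{n,i}$ be the classical solutions. Then $(A^{n,1},A^{n,2},L^{n,1})$ is tight. For each limit point $(A^1,A^2,L)$, the processes $X^i=x+A^i+L$ are solutions with respect to a common filtration.

*Proof.* By Itô's formula, the classical solutions satisfy (4.1) with $c=1$, $h=0$. So they satisfy (4.3) uniformly in $n$, and Kolmogorov's criterion gives tightness. By Skorokhod's representation theorem we may assume that, almost surely, $A^{n,i}\to A^i$ locally uniformly and $L^{n,i}\to L$ in the Skorokhod topology. The independence of future noise increments from the joint past passes to the limit.

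Realise a test pair $(f,F)$ along $b^{n,i}$ by Lemma 7, and write Itô's formula for $f^n(X^{n,i}_t)$ at a fixed time $t$. All terms except the martingale converge almost surely. In the martingale, replacing $f^n$ by $f$ costs $O(\|f^n-f\|_{C_b^1})$ in $L^2$. The part with $|z|\le\eta$ is $O(\eta^{1-\alpha/2})$ in $L^2$, uniformly in $n$ and for the limit process. The part with $|z|>\eta$ is a finite sum over jumps minus a time integral. It converges almost surely, because $L$ almost surely has no jump at time $t$ and none of size $\pm\eta$. Let $n\to\infty$ and then $\eta\to0$. ∎

Lemma 8 gives existence. For any solution, $h\in C_b^\infty$ and $\lambda\ge\lambda_0$, identity (4.1) with $c=0$ gives
$$\mathsf E\Big[\int_r^\infty e^{-\lambda(t-r)}h(X_t)dt\ \Big|\ \mathcal F_r\Big]=U_b(0,h)(X_r).\tag{4.4}$$
By uniqueness of Laplace transforms, right-continuity, and induction on the number of times, this determines the finite-dimensional distributions of $X$. Since $A$ is continuous, $L$ has the same jumps as $X$. As $L$ is a fixed measurable function of its jumps, the law of $(X,L)$ is unique. Lemma 8 then gives the convergence in law. ∎

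We record an occupation estimate. For $\ell>1$, every solution satisfies
$$\mathsf E\int_0^Th(X_t)dt\le C\|h\|_\ell\qquad\text{for all lower semicontinuous }h\ge0.\tag{4.5}$$
To see this, assume $\ell\le3/2$. By (2.1), $\|h\|_{2a/3-a/\ell,\,3/2}\lesssim\|h\|_\ell$, and $2a/3-a/\ell>-a/3$. Take $p=3$ and $s$ so close to $2a/3$ that $\theta-s<a-2s\le2a/3-a/\ell$. Then (4.4) gives (4.5) for smooth $h$. Mollification and monotone convergence give the general case.

## 5. Proof of Theorem 1

### The Zvonkin transform

The following setup is also used in Section 6. Fix admissible parameters and let $u=U_b\zeta_b$. By (2.5) and (3.6) we can fix $\lambda$ so large that $\|u'\|_\infty<1/10$. By (3.6),
$$u=R_\lambda v,\qquad v=g\prec b+h,\qquad g=1+u',\qquad(g,h)\in\mathbb D.\tag{5.1}$$
With $\phi=\mathrm{id}+u$, every solution satisfies
$$\phi(X_t)=\phi(x)+\lambda\int_0^tu(X_r)dr+M_t^\phi.$$
For $y,y'\in\mathbb R$ put
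$$Z=\phi(y)-\phi(y'),\qquad H(z)=u(y+z)-u(y)-u(y'+z)+u(y'),\qquad Q(y,y')=\int H^2d\nu .$$
The function $Q$ is bounded. Every point between $Z$ and $Z+H(z)$ has modulus between $0.7|y-y'|$ and $1.3|y-y'|$.

Choose a continuous $\omega\ge0$, supported in $[1/4,2]$ and positive on $[1/3,3/2]$, with $\int\omega=1$. Let $\Psi_k$ be the even function with $\Psi_k(0)=0$ and $\Psi_k''(t)=2^k\omega(2^k|t|)$. Then $|\Psi_k'|\le1$, and $\Psi_k(t)\to|t|$ uniformly. Define
$$\Gamma_k(y,y')=\int[\Psi_k(Z+H)-\Psi_k(Z)-H\Psi_k'(Z)]\,d\nu .$$
Taylor's formula gives
$$2^kQ\,\mathbf 1_{\{2^{-k-1}<|y-y'|\le2^{-k}\}}\ \lesssim\ \Gamma_k\ \lesssim\ 2^kQ\,\mathbf 1_{\{2^{-k-3}\le|y-y'|\le2^{2-k}\}}.\tag{5.2}$$

### Step 1: exact regularity of $u$

In case (a) we may assume $q\in(2,3]$, and we set $m_j\equiv1$. Put $\iota=a/2-a/q\in(0,a/6]$. By (2.2), $b\in\mathcal N_3^{-2a/3+\iota}$. So $b\in\mathcal W$, and the parameters
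$$p=3,\qquad s=2a/3-2\iota/3,\qquad\theta=a/3+\iota/2$$
are admissible. Again by (2.2), $h\in\mathcal N_{3/2}^{-a/3+7\iota/6}\subset\mathcal N_q^{-a/2+\iota/6}$.

In case (b), $b\in\mathcal C^\beta$ for all $\beta<-a/2$. Take $p=q=\infty$ and any $s,\theta$ as in (3.1). Then $h\in\mathcal C^{-a/3}$.

In both cases $\|\Delta_j(g\prec b)\|_q\lesssim\sum_{|l-j|\le3}\|b_l\|_q$. Hence $\|v_j\|_q\lesssim m_j2^{ja/2}$, and by (2.4),
$$\|u_j\|_q\lesssim m_j2^{-j(\alpha+1)/2}.\tag{5.3}$$

### Step 2: an upper bound for $Q$

Let $G[f](y)=\|f(y+\cdot)-f(y)\|_{L^2(\nu)}$. If $f$ has spectrum in $|\xi|\le2^{j+1}$, Minkowski's inequality in $\|\cdot\|_{q/2}$ gives
$$\|G[f]\|_q^2\le\int\|f(\cdot+z)-f\|_q^2\,\nu(dz)\lesssim\|f\|_q^2\int\min(1,2^j|z|)^2\nu(dz)\lesssim2^{j\alpha}\|f\|_q^2.$$
Define the lower semicontinuous function
$$W_k(y)=2^{k/2}\Big(\sum_{j\le k}\int_{|t|\le2^{2-k}}G[u_j'](y+t)\,dt+\sum_{j>k}G[u_j](y)\Big).$$
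By (5.3) and $m_{j+1}/m_j\to1$,
$$\|W_k\|_q\lesssim\sum_j2^{-|j-k|/2}m_j\lesssim m_k.\tag{5.4}$$
The contribution of $u_j$ to $H(z)$ equals $\int_{y'}^y[u_j'(t+z)-u_j'(t)]dt$. Use this form for $j\le k$ and the triangle inequality for $j>k$. We obtain
$$2^{k/2}Q(y,y')^{1/2}\le W_k(y)+W_k(y')\qquad\text{if }|y-y'|\le2^{2-k}.\tag{5.5}$$

### Step 3: pathwise uniqueness

Let $X^1,X^2$ be solutions with the same noise and filtration. Put $Z_t=\phi(X^1_t)-\phi(X^2_t)$ and
$$\gamma_k=\mathsf E\int_0^T\Gamma_k(X^1_t,X^2_t)dt,\qquad t_k=\mathsf E\int_0^T\mathbf 1_{\{2^{-k-3}\le|X^1_t-X^2_t|\le2^{2-k}\}}dt.$$
Then $\sum_kt_k\le6T$. We claim that $\liminf_k\gamma_k=0$.

In case (a), fix $q'\in(2,q)$. By (5.2), (5.5) and Hölder's inequality,
$$\gamma_k\lesssim t_k^{1-2/q'}\sum_{i=1,2}\Big(\mathsf E\int_0^TW_k(X_t^i)^{q'}dt\Big)^{2/q'}.$$
The expectations are bounded uniformly in $k$, by (4.5) with $\ell=q/q'$ and (5.4). So $\gamma_k\to0$.

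In case (b), $\gamma_k\lesssim m_k^2t_k$. If $\liminf\gamma_k>0$, then $m_k^{-2}\lesssim t_k$ for large $k$, contradicting $\sum m_k^{-2}=\infty$. This proves the claim.

The process $Z$ is the sum of a square-integrable martingale and the integral of a bounded drift. Since $|u(X^1)-u(X^2)|\le|Z|$, Itô's formula gives
$$\mathsf E\Psi_k(Z_t)\le\lambda\int_0^t\mathsf E|Z_r|dr+\gamma_k\qquad(t\le T).$$
Let $k\to\infty$ along a subsequence with $\gamma_k\to0$. Gronwall's lemma gives $Z\equiv0$, so $X^1=X^2$.

### Step 4: strong existence

Let all $X^n$ be driven by the same $L$. By Lemma 8 and Step 3, any pair of subsequences of $(A^n)$ has a joint subsequence converging in law to a measure on the diagonal. By the Gyöngy–Krylov criterion [GK, Lemma 1.1], this implies that $A^n$ converges in probability. The limit is adapted to the completed filtration of $L$, and by Lemma 8 it yields a solution $X=\Xi(L)$, with $\Xi$ measurable.

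By uniqueness of the joint law, every solution $(X',L')$ satisfies $X'=\Xi(L')$. So pathwise uniqueness holds even for solutions on different filtrations. ∎

## 6. Proof of Theorem 2

We use the setup of Section 5 with $p=\infty$.

### Step 1: a lower bound for $Q$

We claim that there are $c>0$ and $k_1\ge k_0$ such that
$$Q(y,y')\ge2c\,2^{-k}\mu_k^2\qquad\text{if }k\ge k_1,\quad y\in O,\quad2^{-k-1}<|y-y'|\le2^{-k}.\tag{6.1}$$

Put $d=y-y'$ and $D=u-u(\cdot-d)$, so that $H(z)=D(y+z)-D(y)$. Let $\varphi_k$ be the symbol of $\Delta_k$, $k\ge1$. On its support, $1/4\le|d\xi|\le2$. Therefore
$$\hat\psi(\xi)=\frac{\varphi_k(\xi)(\lambda+|\xi|^\alpha)}{1-e^{-id\xi}}$$
defines a kernel with $\int\psi=0$ and $|\psi(z)|\lesssim2^{k(1+\alpha)}(1+2^k|z|)^{-3}$. Moreover $v_k=\psi*D$, so
$$v_k(\bar y)=\int\psi(\bar y-y-z)H(z)dz.$$
By the Cauchy–Schwarz inequality,
$$|v_k(\bar y)|^2\lesssim Q(y,y')\int|\psi(\bar y-y-z)|^2|z|^{1+\alpha}dz\lesssim Q(y,y')\,2^{k\alpha}(1+2^k|y-\bar y|)^4 .$$

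Now use (5.1), estimate (3.5) with $K$ the identity, and $\|S_kg-g\|_\infty\lesssim2^{-k\theta}$. They give
$$\|v_k-g\,b_k\|_\infty\lesssim2^{k(s-\theta)}\le2^{ka/3}.$$
Since $g\ge0.9$, we conclude that
$$Q(y,y')^{1/2}\gtrsim2^{-k\alpha/2}\big(0.9\,\mu_k2^{ka/2}-C2^{ka/3}\big).$$
As $\mu_k\to\infty$, this proves (6.1).

### Step 2: almost identical noises

For each large $n$, choose $b^n=S_{n'}b$ with $n'\ge n$. Let $u^n=U_{b^n}\zeta_{b^n}$, and let $\phi^n,Q^n,\Gamma^n_k$ be the associated objects. As $n'\to\infty$, $u^n\to u$ in $C_b^1$, and hence $Q^n\to Q$ uniformly. So we can take $n'$ large enough that:

* $\|(u^n)'\|_\infty<1/10$;
* $Q^n$ satisfies (6.1) for $k_1\le k\le n$, with $c$ in place of $2c$.

Let $\bar L^0,\bar L^1,\bar L^2$ be independent copies of $L$. Put $\varepsilon_n=2^{-na/2}$ and
$$L^{n,i}=(1-\varepsilon_n)^{1/\alpha}\bar L^0+\varepsilon_n^{1/\alpha}\bar L^i,\qquad i=1,2.$$
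These noises satisfy the assumptions of Lemma 8. They have common jumps with intensity $(1-\varepsilon_n)\nu$, and each has its own jumps with intensity $\varepsilon_n\nu$. Let $X^{n,i}$ be the classical solution with drift $b^n$ and noise $L^{n,i}$, and put $Z^n=\phi^n(X^{n,1})-\phi^n(X^{n,2})$. By (4.3), $\mathsf E|Z^n_T|\le C$ uniformly in $n$. The drift of $Z^n$ is also uniformly bounded.

Let $\Psi$ be convex and $C^2$, with $\Psi(0)=0$, $|\Psi'|\le4$ and $\Psi''$ bounded. In Itô's formula for $\Psi(Z^n_T)$, each of the three kinds of jumps contributes a nonnegative second-order term. By the two bounds just noted, each of these terms has expectation at most $C$, independently of $n$ and $\Psi$.

First take $\Psi=\Psi_k$ and keep the common jumps. This gives $\mathsf E\int_0^T\Gamma^n_k(X^{n,1}_t,X^{n,2}_t)dt\le C$. By (5.2) and (6.1),
$$\mathsf E\int_0^T\mathbf 1_{\{X^{n,1}_t\in O,\ 2^{-k-1}<|X^{n,1}_t-X^{n,2}_t|\le2^{-k}\}}dt\le C\mu_k^{-2}\qquad(k_1\le k\le n).$$

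Next take $\Psi$ with $\Psi''\ge2^n$ on $[-3\cdot2^{-n},3\cdot2^{-n}]$, and keep the jumps of $L^{n,1}$ alone. Such a jump of size $z$ moves $Z^n$ by an amount between $0.9|z|$ and $1.1|z|$. When $|X^{n,1}-X^{n,2}|\le2^{-n}$, the jumps with $|z|\le2^{-n}$ therefore contribute at rate
$$\gtrsim\varepsilon_n2^n\int_{|z|\le2^{-n}}z^2\nu(dz)\asymp2^{na/2}.$$
So the expected time spent in this region is at most $C2^{-na/2}$.

Adding these estimates, for $k_1\le k\le n$,
$$\mathsf E\int_0^T\mathbf 1_{\{X^{n,1}_t\in O,\ |X^{n,1}_t-X^{n,2}_t|<2^{-k}\}}dt\le C\sum_{l\ge k}\mu_l^{-2}+C2^{-na/2}.$$

### Step 3: the limit

Lemma 8 gives limiting solutions $X^1,X^2$ with the same noise and filtration. The set in the last indicator is open, so Fatou's lemma applies as $n\to\infty$. Letting $k\to\infty$ afterwards gives
$$\mathsf E\int_0^T\mathbf 1_{\{X^1_t=X^2_t\in O\}}dt=0 .$$
By right-continuity, $X^1$ stays in $O$ for a positive time. Hence $X^1$ and $X^2$ almost surely differ on every interval $[0,\tau]$.

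If a strong solution $\Xi(L)$ existed, uniqueness of the joint law would force $X^1=\Xi(L)=X^2$. So there is none. ∎

## 7. Proofs of Corollary 4 and Theorem 3(b)

**Corollary 4(ii).** The block $b_k$ is exactly the $k$-th term of the series. So $\|b_k\|_\infty=m_k2^{ka/2}$, and $\mu_k\asymp m_k$ with $O=\mathbb R$. Apply Theorems 1(b) and 2.

**Corollary 4(i).** Suppose $\beta\ge-a/2$. Define $\bar p\ge p$ by $1/\bar p=(1/p-\beta-a/2)_+$. Then $1/\bar p<a/2$, and the Besov embedding gives $B^\beta_{p,q}\subset B^{-a/2}_{\bar p,\infty}$. By Hölder's inequality, $\|f\|_{a\bar p}\le\|f\|_{L^{\bar p}}$. Hence $B^\beta_{p,q}\subset\mathcal N^{-a/2}_{a\bar p}$ with $a\bar p>2$, and Theorem 1(a) applies.

For the converse, take the series in (ii) with $m_k=k$. Multiply it by a function in $C_c^\infty$ that equals $1$ near $x$. The product has compact support and lies in $\mathcal C^\beta$ for all $\beta<-a/2$. Hence it lies in every $B^\beta_{p,q}$ with $\beta<-a/2$. On a smaller neighbourhood of $x$, the cutoff changes $b_k$ by $O(1)$, because the kernel of $\Delta_k$ decays rapidly. So $\mu_k\gtrsim k$ for a small $O$ and large $k$, and Theorem 2 applies.

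**Corollary 4(iii).** The assumption gives $\|b_j\|_1\lesssim1$ and $\|b_j\|_\infty\lesssim2^{j\eta}$. Hence $\|b_j\|_q\lesssim2^{j\eta(1-1/q)}\le2^{ja/2}$ for $q>2$ close to $2$. The Kato condition defining $K_\eta$ is
$$\lim_{r\to0}\sup_y\int_{|z-y|<r}|z-y|^{\eta-1}|b|(dz)=0,$$
and it implies the assumption.

**Corollary 4(iv).** Take the period to be $2\pi$. Almost surely $b\in\mathcal C^\beta$ for all $\beta<-1/2$, and $-1/2>-2a/3$ because $\alpha>7/4$. The block $b_k$ is a stationary Gaussian process with covariance proportional to $\sum_{n\in\mathbb Z}\varphi_k(n)^2e^{iny}$. Its variance is $\asymp2^k$. By summation by parts, its correlation at distance $d\le\pi$ is $O((2^kd)^{-1})$.

Fix $0<\eta<(1-a)/6$ and an integer $m>2/\eta$. Consider the $m$ values $b_k(y_0+l2^{-k(1-\eta)})$, $1\le l\le m$. Their correlation matrix does not depend on $y_0$ and tends to the identity. So the probability that all of them have modulus at most $2^{k(1/2-\eta)}$ is $O(2^{-k\eta m})=O(4^{-k})$.

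Take a union bound over $y_0\in2^{-k}\mathbb Z\cap[0,2\pi]$ and apply the Borel–Cantelli lemma. Almost surely, with $O=\mathbb R$, we get $\mu_k\gtrsim2^{k((1-a)/2-3\eta)}$ for all large $k$. Theorem 2 applies. ∎

**Theorem 3(b).** The mechanism is the one known in physics as a Lévy ratchet. Write $X[b]$ for the classical solution with smooth drift $b$, and put
$$e^n(y)=n^{2a/3}(\cos ny+\cos2ny).$$
We first show that, for $\bar b\in C_b^\infty$ and $\tau>0$,
$$X[\bar b+\tau e^n]\to X[\bar b+\tau^3c_*]\quad\text{in probability, locally uniformly.}\tag{7.1}$$

On trigonometric polynomials let $K_0=\partial(-\mathcal L)^{-1}$, with $K_01=0$, and let $\langle\cdot\rangle$ denote the mean. Put $v^1=\tau e^n$ and $v^{l+1}=v^1K_0v^l$. By scaling, $\|v^l\|_\infty=O(n^{a-la/3})$. Since $K_0$ is antisymmetric, $\langle v^1\rangle=\langle v^2\rangle=0$ and
$$\langle v^3\rangle=-\langle v^1(K_0v^1)^2\rangle=-\tau^3\big\langle(\cos y+\cos2y)(\sin y+2^{-a}\sin2y)^2\big\rangle=\tau^3\,\frac{1-2^{1-a}}4=\tau^3c_*.$$
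Let $w=(-\mathcal L)^{-1}(v^1+v^2+v^3-\tau^3c_*)$, with mean zero. Then $\|w\|_{C_b^1}+\|v^4\|_\infty=O(n^{-a/3})$, and
$$\mathcal Lw+(\bar b+v^1)(1+w')=\bar b+\tau^3c_*+v^4+\bar bw'.$$
Apply Itô's formula to $\mathrm{id}+w$, and Doob's inequality to $M^w$. This shows that $X[\bar b+\tau e^n]$ solves the equation with drift $\bar b+\tau^3c_*$, up to an additive error that tends to $0$ in probability, locally uniformly. Gronwall's lemma gives (7.1).

Now fix an integer $m$, let $\tau=m^{-1/3}$, and fix a metric for the convergence in (7.1). Define
$$b^{m,l}=(1-l/m)c_*+\tau\sum_{i\le l}e^{n_i},\qquad0\le l\le m.$$
By (7.1), we can choose powers of four $n_1<\dots<n_m$ one after another so that $X[b^{m,l}]$ is within $m^{-2}$ of $X[b^{m,l-1}]$. Then $X[b^{m,m}]$ is within $1/m$ of $x+L_t+c_*t$. The frequencies of $b^{m,m}$ lie in distinct blocks, so $\|b^{m,m}\|_{\mathcal C^{-2a/3}}\le m^{-1/3}$. ∎

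## 8. Proof of Proposition 5

**(i)** Continuity of $A$ was shown after (4.3). Put $\zeta^\varepsilon=\zeta_b-(0,b^\varepsilon)$. By (4.1), $A-A^\varepsilon=\mathcal I(U_b\zeta^\varepsilon)$. We have $V_b\zeta^\varepsilon=b-b^\varepsilon$, so
$$\mathcal A_b\zeta^\varepsilon=J_bK_\lambda^\varepsilon V_b\zeta_b.$$
This has norm $O(\varepsilon^\delta)$ by Lemma 6 and (3.3). Hence $U_b\zeta^\varepsilon=R_\lambda v$ with
$$v=(b-b^\varepsilon)+V_b(1-\mathcal A_b)^{-1}\mathcal A_b\zeta^\varepsilon,\qquad\|v\|_{\mathcal C^{-\sigma-\delta}}\lesssim\varepsilon^\delta,$$
uniformly in $\lambda\ge\lambda_0$. Apply (4.2) with $\lambda=\max(\lambda_0,(t-r)^{-1})$. This gives (1.2) with $\eta=\delta$ and $\kappa_0=1-(\sigma+\delta)/\alpha>1/2$. Locally uniform convergence follows from Kolmogorov's criterion.

**(iii)** In [ABM, Section 2.1] the solution is constructed as a subsequential limit in law of $(X^n,A^n)$, for smooth $b^n\to b$. By Theorem 3(a), its joint law with $L$ is that of our solution. By Theorem 1, our solution is a function of $L$, so the two coincide.

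**(ii)** Take $p=\infty$. Necessity follows from (i) and from (4.3) with $s\downarrow a/2$.

For sufficiency, assume (1.2), with $\eta\le1$, and (1.3). Fix $t$, admissible parameters and $\lambda\ge\lambda_0$. Write $\Lambda(f)=\int_0^tf(X_r)dr$. We must prove (4.1).

*Step 1: Young integrals.* We use the following elementary fact, as in [ABM]. Suppose
$$\sup_{r\le T}\|G_r\|_{L^2}+[G]_\gamma\le C_1,\qquad[B]_\kappa\le C_2,\qquad\gamma+\kappa>1.$$
By Cauchy–Schwarz, consecutive dyadic Riemann sums for $\int_0^tG\,dB$ differ by $O(C_1C_22^{-n(\gamma+\kappa-1)})$ in $L^1$. So they converge, and the limit has $L^1$-norm $\lesssim C_1C_2$.

By (1.3) and the scaling of $L$, we have $[g(X)]_{\gamma/\alpha}\lesssim\|g\|_{\mathcal C^\gamma}$ for $0<\gamma<\alpha/2$. Since $\mathsf E\min(1,L_r^2)\lesssim r$, we also have $[g(X)]_{1/2}\lesssim\|g\|_{C_b^1}$. So for $g\in C_b^\infty$ the integral $Y(g)=\int_0^tg(X)dA$ is defined, and
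$$\|Y(g)\|_{L^1}\lesssim\|g\|_{\mathcal C^\gamma}\quad(\gamma>a/2),\qquad\|Y(g)-\Lambda(gb^\varepsilon)\|_{L^1}\lesssim\varepsilon^\eta\|g\|_{C_b^1}.\tag{8.1}$$

For $w\in C_b^\infty$, apply Itô's formula to $w(x+A^\varepsilon+L)$ and let $\varepsilon\to0$. The integral against $A^\varepsilon$ converges to $Y(w')$, because each Riemann sum converges and the error bound above is uniform in $\varepsilon$. We obtain
$$\mathcal I_t(w)=\Lambda((\lambda-\mathcal L)w)-Y(w').\tag{8.2}$$
Taking $w=R_\lambda f$ and using (8.1) gives
$$\|\Lambda(f)\|_{L^1}\lesssim\|f\|_{\mathcal C^{-\gamma}}\qquad(f\in C_b^\infty,\ 0<\gamma<a/2).\tag{8.3}$$

*Step 2: the paraproduct.* For $g\in C_b^\infty$, the function $b\prec g+b\circ g=\sum_lg_l\,S_{l+2}b$ is in $C_b^\infty$. Put
$$P(g)=Y(g)-\Lambda(b\prec g+b\circ g).$$
For a single block,
$$P(g_j)=\big[Y(g_j)-\Lambda(g_jb^\varepsilon)\big]+\Lambda\Big(\sum_{|l-j|\le1}\Delta_lg_j\;S_{l+2}(b^\varepsilon-b)\Big)+\Lambda(g_j\prec b^\varepsilon).$$
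In the middle term, $\|S_{l+2}(b^\varepsilon-b)\|_\infty\lesssim\varepsilon4^j$. For each small $\iota>0$, the hypothesis on $b$ gives $\|b^\varepsilon\|_{\mathcal C^{-a/2+\iota}}\lesssim\varepsilon^{-2\iota}$. By (8.1), (8.3) and (2.3),
$$\|P(g_j)\|_{L^1}\lesssim\big(\varepsilon^\eta2^j+\varepsilon4^j+\varepsilon^{-2\iota}\big)\|g_j\|_\infty .$$
Choose $\varepsilon=4^{-j/\eta}$ and sum over $j$. Since $\iota$ is arbitrary, $\|P(g)\|_{L^1}\lesssim\|g\|_{\mathcal C^\gamma}$ for every $\gamma>0$.

Thus $\hat\Lambda(g,h)=P(g)+\Lambda(h)$ is bounded on smooth pairs for the norm of $\mathcal C^{a/3}\times\mathcal C^{-a/3}$. Extend it to the closure of the smooth pairs in this norm. That closure contains $\mathbb D$ for every admissible $\theta$. By construction, $\hat\Lambda(J_bg)=Y(g)$ for smooth $g$. In particular $\hat\Lambda(\zeta_b)=\hat\Lambda(J_b1)=A_t$.

*Step 3: the resolvent identity.* We claim that
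$$\mathcal I_t(R_\lambda V_b\zeta)=\hat\Lambda(\zeta)-\hat\Lambda(\mathcal A_b\zeta)\qquad(\zeta\in\mathbb D).\tag{8.4}$$
Both sides remain continuous in $\zeta$ when $\theta$ is slightly decreased, and $S_n\zeta\to\zeta$ in that weaker norm. So we may assume that $\zeta=(g,h)$ is smooth. Then
$$V_b\zeta=gb+\tilde h,\qquad\tilde h=h-b\prec g-b\circ g\in C_b^\infty,\qquad\hat\Lambda(\zeta)=Y(g)+\Lambda(\tilde h).$$

Apply (8.2) to $w=R_\lambda(\rho_\varepsilon*V_b\zeta)$ and let $\varepsilon\to0$. By (2.5), the left side tends to $\mathcal I_t(R_\lambda V_b\zeta)$. By Lemma 6 and (3.3),
$$Y(w')=\hat\Lambda(\mathcal A_b\zeta-J_bK_\lambda^\varepsilon V_b\zeta)\to\hat\Lambda(\mathcal A_b\zeta).$$
For the last term, write
$$\big(\rho_\varepsilon*(gb)-gb^\varepsilon\big)(y)=\sum_j\int\psi(z)b_j(y-z)dz,\qquad\psi(z)=\rho_\varepsilon(z)(g(y-z)-g(y)).$$
Here $\|\psi\|_{L^1}\lesssim\varepsilon$ and $\|\psi'\|_{L^1}\lesssim1$. So the sum is $\lesssim\sum_j2^{js}\min(\varepsilon,2^{-j})\lesssim\varepsilon^{1-s}$, uniformly in $y$. With (8.1), this gives $\Lambda(\rho_\varepsilon*V_b\zeta)\to Y(g)+\Lambda(\tilde h)$, and (8.4) follows.

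Finally, apply (8.4) to $(1-\mathcal A_b)^{-1}\zeta$. This gives $\mathcal I_t(U_b\zeta)=\hat\Lambda(\zeta)$. For $\zeta=c\zeta_b+(0,h)$, this is (4.1). ∎

**Remark (why the approximations of the drift integral must be restricted).** Let $b=\sum_{k\ge1}2^{ka/2}\cos(2^ky)\in\mathcal C^{-a/2}$. No sequence in $C_b^\infty$ converges to $b$ in the norm of $\mathcal C^{-a/2}$, so the condition of [ABM] is vacuous in that norm.

In weaker norms it fails. The functions $f^n=2^{na/2}\sin(2^ny)$ tend to $0$ in every $\mathcal C^\beta$ with $\beta<-a/2$, and $K_\lambda f^n=(1+o(1))2^{-na/2}\cos(2^ny)$. The second component of $J_bK_\lambda f^n$ is $K_\lambda f^n\cdot S_{n+2}b$. It equals $\frac12+o(1)$ plus a uniformly bounded function with spectrum in $|\xi|\ge2^{n-1}$. Hence $J_bK_\lambda f^n\to(0,\frac12)$ in $\mathbb D$, and
$$U_b(0,f^n)=R_\lambda f^n+U_bJ_bK_\lambda f^n\to U_b(0,\tfrac12)\quad\text{in }C_b^1.$$
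By (4.1), $\int_0^tf^n(X_r)dr\to t/2$. So $X$ is the limit of the classical solutions along every approximating sequence, while the limit of $\int_0^tb^n(X_r)dr$ depends on the sequence.
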